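# Spherical functions of every K-type on quantum symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Letzter proved that the zonal spherical functions of a standard quantum symmetric pair with reduced restricted root system are Macdonald polynomials. We extend her theorem from the trivial K-type to every K-type that occurs in a finite-dimensional module, in every rank and with arbitrary multiplicities. The spherical functions are the orthogonal polynomials for Macdonald's weight in an explicit module of vector-valued Laurent polynomials. We find their norms, their duality and their difference equations. For single-petaled K-types we express them through nonsymmetric Macdonald polynomials. The duality and the difference equations hold for every Satake diagram.

## 1. Previous results and what is new

Letzter's theorem [L2, Theorem 8.2] unified work of Koornwinder, Noumi, Sugitani, Dijkhuizen and Stokman. The scalar theory is now essentially complete. Meereboer [Me] treated characters. Schlösser [S] treated nonreduced root systems and nonstandard parameters in all types except FII, and Han [H] settled FII.

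For K-types of higher dimension, the best results I know are these.

- Etingof–Kirillov [EK] and Oblomkov–Stokman [OS] treat special K-types whose spherical functions take values in a line on the torus.
- In the group case there are the trace functions and dynamical Weyl group of Etingof–Varchenko [EV], and Balagović's restriction theorem [Ba].
- For general pairs, Meereboer and Schlösser [MS] prove orthogonality and the existence of radial parts. They identify the functions in rank one, for small K-types, and in three examples of rank two.

This paper proves three theorems.

- **Theorem A** gives Macdonald duality and the extreme coefficients of the difference operators, for every K-type and every Satake diagram.
- **Theorem B** determines the spherical functions of every K-type, with their norms, for every pair covered by Letzter's theorem.
- **Theorem C** realizes nonsymmetric Macdonald theory on these spaces.

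Section 9 reduces spherical functions with K-types on both sides to the ones treated here. To my knowledge the three theorems are new outside the cases listed above, except for the orthogonality and the bare existence of difference operators, which are in [MS].

Letzter's theorem is used as an input. The classical models for Theorems B and C are Kostant's branching law [Kos] and Oda's single-petaled K-types [O]. The idea of proving Macdonald's symmetry with the braiding comes from [EK]. Using duality to exchange Pieri rules and difference equations is due to Koornwinder.

I do not treat nonstandard parameters. For nonreduced root systems I do not evaluate the matrices $G_w$ of Theorem A.

## 2. Setting and results

### 2.1 The pair

Fix a transcendental $q\in(0,1)$. Letzter's ground field is isomorphic to $\mathbb C$ compatibly with the rational powers of $q$, so her results apply. Let $U=U_q(\mathfrak g)$, with
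$$\Delta E_j=E_j\otimes1+K_j\otimes E_j,\qquad \Delta F_j=F_j\otimes K_j^{-1}+1\otimes F_j,\qquad E_j^*=F_jK_j,\quad K_j^*=K_j .$$
Unless stated otherwise, $U$-modules are finite-dimensional, unitary and of type 1. The operator $K_\gamma$ acts on weight $\nu$ by $q^{(\gamma,\nu)}$, and $S^2(u)=K_{-2\rho}uK_{2\rho}$. Inner products are linear in the first variable. We write $\xi^\dagger=\langle\,\cdot\,,\xi\rangle$ and $\operatorname{tr}_qZ=\operatorname{tr}(K_{2\rho}Z)$. The simple module $L(\lambda)$ has a unit highest weight vector $v_\lambda$.

Fix an irreducible Satake diagram, with involution $\Theta$. Let $R$ be the set of nonzero $\alpha-\Theta\alpha$, for $\alpha$ a root. This is twice the restricted root system. It has simple roots $a_i$, Weyl group $W$, longest element $w_0$, weight lattice $\Lambda$ and dominant weights $\Lambda^+$. Write $\mu\le\lambda$ if $\lambda-\mu\in\mathbb NR^+$, and put
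$$\lambda^*=-w_0\lambda,\qquad \Omega(\lambda)=\{\nu\in\Lambda: w\nu\le\lambda\text{ for all }w\in W\},\qquad m_\lambda=\sum_{\nu\in W\lambda}e^\nu .$$
Let $\mathbb T=\operatorname{Hom}(\Lambda,\mathbb C^\times)$, with compact form $\mathbb T_c$, and write $e^\nu(x)=x^\nu$. The point $q^\gamma\in\mathbb T$ is $\nu\mapsto q^{(\gamma,\nu)}$. Note that $w_0q^\rho=q^{-\rho}$.

Let $\mathcal M$ be generated by the $E_j,F_j$ for black $j$ and the $K_\beta$ for $\Theta$-fixed $\beta$ in the root lattice. Letzter's standard left coideal subalgebra $B$ is generated by $\mathcal M$ and the elements
$$F_jK_j+c_j\tilde\theta(F_j)K_j\qquad(j\text{ white}),$$
whose second summand has the positive weight $-\Theta\alpha_j$. We choose the $c_j$ so that $B^*=B$, which is always possible [L1, §3], [DM]. We use three facts.

**(F1) Iwasawa decomposition** ([L2, Theorem 2.2], [Ko, §6]). We have $U=BU^{\ge0}$ and $U\cong B\otimes_{\mathcal M}U_{\mathfrak p}$, where $U^{\ge0}$ is the Borel subalgebra and $U_{\mathfrak p}=\mathcal MU^{\ge0}$.

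**(F2) Cartan–Helgason theorem** ([L1, §3]). The space $L(\lambda)^B$ is zero unless $\lambda\in\Lambda^+$. In that case it is spanned by a vector $\xi_\lambda=\sum_{\nu\le\lambda}\xi_{\lambda,\nu}$, where $\xi_{\lambda,\nu}$ has weight $\nu$ and $\xi_{\lambda,\lambda}=v_\lambda$.

**(F3) Weyl invariance** ([L1, §5]). The polynomials $P_\lambda=\sum_\nu q^{(\rho,\nu-\lambda)}\|\xi_{\lambda,\nu}\|^2e^\nu$ form a basis of $\mathbb C[\Lambda]^W$.

By (F3), the weights of $\xi_\lambda$ lie in $\Omega(\lambda)$. Put
$$p_\lambda=P_\lambda(q^{\pm\rho})=q^{-(\rho,\lambda)}\|\xi_\lambda\|^2,\qquad y_\lambda=q^{\rho+\lambda^*}.$$
Define the functional $h$ on $\mathbb C[\Lambda]^W$ by $h(P_\lambda)=\delta_{\lambda0}$.

### 2.2 Spherical functions

A *$B$-type* (a quantum K-type) is a $B$-submodule $V$ of a $U$-module. It need not be simple. Let $V^M$ consist of the vectors of $V$ that are killed by the black $E_j,F_j$ and have all their weights in $\Lambda$.

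For $A\in\operatorname{Hom}_B(L(\lambda),V)$, the map $u\mapsto A(u\xi_\lambda)$ is an elementary spherical function of type $V$. Its $\rho$-shifted restriction to the torus is
$$\phi_A(x)=q^{-(\rho,\lambda)}A(xK_\rho\xi_\lambda)=\sum_\nu q^{(\rho,\nu-\lambda)}A(\xi_{\lambda,\nu})\,x^\nu ,$$
an element of $V^M\otimes\mathbb C[\Lambda]$. Let $\mathcal S_\lambda=\mathcal S_\lambda(V)$ be the space of these functions, and let $\mathcal S=\sum_\lambda\mathcal S_\lambda$. For $\phi\in\mathcal S_\lambda$, let $\phi^+$ and $\phi^-$ be the coefficients of $e^\lambda$ and $e^{w_0\lambda}$. Put $(\Gamma_\nu\phi)(x)=\phi(xq^\nu)$.

**Theorem A.** *Take any Satake diagram and any $B$-type $V$.*

1. *For $\phi,\psi\in\mathcal S$, the function $\langle\phi(x),\psi(x)\rangle$ on $\mathbb T_c$ lies in $\mathbb C[\Lambda]^W$. The form $(\phi,\psi)=h(\langle\phi,\psi\rangle)$ is positive definite, and the $\mathcal S_\lambda$ are mutually orthogonal. There are unique rational $GL(V^M)$-valued functions $G_w$ with*
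$$\phi(wx)=G_w(x)\phi(x)\qquad(\phi\in\mathcal S).$$
*They are unitary on $\mathbb T_c$, and $G_{ww'}(x)=G_w(w'x)G_{w'}(x)$.*

2. *(Duality.) For $\phi\in\mathcal S_\lambda$ and $\psi\in\mathcal S_\mu$,*
$$p_\mu\,\langle\phi(y_\mu),\psi^-\rangle=p_\lambda\,\langle\phi^-,\psi(y_\lambda)\rangle .$$

3. *For $\omega\in\Lambda^+$ there is a unique operator $D_\omega=\sum_{\nu\in\Omega(\omega)}C_\nu(x)\Gamma_\nu$, with rational matrix coefficients, that acts on each $\mathcal S_\lambda$ by $m_\omega(q^{\lambda+\rho})$. These operators commute, and*
$$C_{w^{-1}\omega}(x)=c_\omega(wx)\,G_w(x)^{-1}G_w(xq^{w^{-1}\omega}),$$
*where $c_\omega$ is a scalar function independent of $V$. For minuscule $\omega$ these are all the coefficients.*

### 2.3 Reduced root systems

Suppose now that $R$ is reduced. Let $2k_a$ be the multiplicity of the restricted root $a/2$. Put
$$q_a=q^{(a,a)/2},\qquad t_a=q_a^{k_a},\qquad \nabla=\prod_{a\in R}\frac{(e^a;q_a)_\infty}{(t_ae^a;q_a)_\infty}.$$
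Write $q_i,t_i$ when $a=a_i$. Then $t_i=q^{(\rho,a_i)}$.

**Letzter's theorem** [L2, Theorem 8.2]. *The $P_\lambda$ are the Macdonald polynomials for $\nabla$. Thus $h(f)=\int_{\mathbb T_c}f\nabla\big/\int_{\mathbb T_c}\nabla$.*

(In the first arXiv version the exponent of $t_a$ has a spurious factor $(\alpha,\alpha)/2$. Lemma 4.4 there has $q_i^{(\rho,\tilde\alpha_i)}$ where its formula (4.13) gives $q^{(\rho,\tilde\alpha_i)}$.)

Each $a_i$ has a rank-one subdiagram. It consists of the white nodes $j$ with $\alpha_j-\Theta\alpha_j=a_i$ and the black components adjacent to them. The corresponding pair $U_{(i)}$, $B_{(i)}=B\cap U_{(i)}$ is a standard quantization of $(\mathfrak{so}_{2k+2},\mathfrak{so}_{2k+1})$, where $k=k_{a_i}$ [L2, §§4, 6].

Let $X_n$ be the simple $U_{(i)}$-module of highest weight $na_i/2$. We will show that $X_n\cong H_0\oplus\dots\oplus H_n$ over $B_{(i)}$, where $H_d$ is the analogue of the spherical harmonics of degree $d$. Let $\pi_{i,d}$ be the orthogonal projection of $V$ onto the isotypic components of the constituents of $H_d$. We will show that these projections preserve $V^M$ and sum to $1$ on it. Define
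$$G_i(z)=\sum_{d\ge0}\ \prod_{l=0}^{d-1}\frac{z-t_iq_i^l}{1-t_iq_i^lz}\ \pi_{i,d},$$
$$\mathcal Q=\{\phi\in V^M\otimes\mathbb C[\Lambda]:\ \phi(s_ix)=G_i(x^{a_i})\phi(x)\text{ for all }i\},$$
$$V^M[\lambda]=\{u\in V^M:\ \pi_{i,d}u=0\text{ whenever }d>\langle\lambda,a_i^\vee\rangle\}.$$
Let $\mathcal Q_{\le\lambda}$ and $\mathcal Q_{<\lambda}$ consist of the elements of $\mathcal Q$ whose exponents are all $\le\lambda$, respectively all $<\lambda$.

**Theorem B.** *Let $R$ be reduced and let $V$ be any $B$-type.*

1. *$\mathcal S=\mathcal Q$. For a reduced word $w=s_{i_r}\cdots s_{i_1}$, with $b_l=s_{i_1}\cdots s_{i_{l-1}}a_{i_l}$,*
$$G_w(x)=G_{i_r}(x^{b_r})\cdots G_{i_1}(x^{b_1}).\tag{1}$$

2. *The map $\phi\mapsto\phi^+$ is a bijection $\mathcal S_\lambda\to V^M[\lambda]$. The function $\phi_{\lambda,u}$ with top coefficient $u$ is the unique element of $\mathcal Q$ of the form $ue^\lambda+(\text{lower terms})$ such that*
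$$\int_{\mathbb T_c}\langle\phi_{\lambda,u},\psi\rangle\nabla=0\qquad\text{for all }\psi\in\mathcal Q_{<\lambda}.$$

3. *(Norms.) $G_{w_0}(y_\lambda)$ maps $V^M$ onto $V^M[\lambda]$. Let $\sigma$ be the product (1) for $w_0$ with every argument set to $0$. If $u=G_{w_0}(y_\lambda)v$ and $u'\in V^M[\lambda]$, then*
$$(\phi_{\lambda,u},\phi_{\lambda,u'})=(P_\lambda,P_\lambda)\,\langle v,\sigma^{-1}u'\rangle .$$

4. *The function $c_\omega$ of Theorem A is*
$$c_\omega=q^{-(\rho,\omega)}\prod_{a\in R^+}\frac{(t_ae^a;q_a)_{\langle\omega,a^\vee\rangle}}{(e^a;q_a)_{\langle\omega,a^\vee\rangle}} .$$

For $V=\mathbb C$ we have $G_i=1$, and part 2 is the statement of Letzter's theorem.

### 2.4 Nonsymmetric Macdonald polynomials

The operators $T_i=t_i+\frac{1-t_ie^{a_i}}{1-e^{a_i}}(s_i-1)$ represent the finite Hecke algebra on $\mathbb C[\Lambda]$. Let $\mathcal E_\lambda$ be the span of the nonsymmetric Macdonald polynomials $\mathsf E_\mu$, $\mu\in W\lambda$, with parameters $q_a,t_a$. We use the following standard facts [M, Chapter 5].

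We have $\mathbb C[\Lambda]=\bigoplus_\lambda\mathcal E_\lambda$, and each $\mathcal E_\lambda$ is stable under the $T_i$. Moreover $\mathcal E_\lambda$ consists of the $f$ with exponents in $\Omega(\lambda)$ such that
$$\int_{\mathbb T_c}f\,\overline{e^\nu\gamma}\;\nabla=0\quad\text{for all }\nu\in\Omega(\lambda)\setminus W\lambda,\qquad\text{where }\gamma=\prod_{a\in R^+}\frac{1-t_ae^a}{1-e^a}.\tag{2}$$
Here $\bar\gamma\nabla$ is Cherednik's weight.

Call a subspace $Y\subset V^M$ *single-petaled* if every $\pi_{i,d}$ preserves it and $\pi_{i,d}Y=0$ for $d\ge2$.

**Theorem C.** *Let $R$ be reduced and $Y$ single-petaled. The operators $\tau_i=t_i\pi_{i,0}-\pi_{i,1}$ represent the Hecke algebra on $Y$. With $\operatorname{pr}_Y$ the orthogonal projection,*
$$\operatorname{pr}_Y\mathcal S_\lambda=\{\phi\in Y\otimes\mathcal E_\lambda:\ \tau_i\phi=T_i\phi\text{ for all }i\}.$$
*In particular:*

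1. *If $\omega$ is minuscule for $R$, with stabilizer $W_\omega$, then*
$$\{\langle\phi,v_\omega\rangle:\phi\in\mathcal S_\lambda(L(\omega))\}=\mathcal E_\lambda^{W_\omega}.$$
2. *For $(\mathfrak{sl}_n,\mathfrak{so}_n)$ and $V=(\mathbb C^n)^{\otimes n}$,*
$$\{\langle\phi,e_1\otimes\dots\otimes e_n\rangle:\phi\in\mathcal S_\lambda(V)\}=\mathcal E_\lambda .$$
3. *If every weight $\nu$ of a $U$-module $N$ satisfies $\langle\nu,a_i^\vee\rangle<2$ for all $i$, then $N^M$ is single-petaled. This holds for the adjoint module of every pair with $R$ reduced.*

## 3. Pairings and the proof of Theorem A(1)

Since $\Delta B\subset U\otimes B$, for any $U$-module $N$ and any $B$-fixed vector $\xi$ the maps
$$n\mapsto n\otimes\xi\qquad\text{and}\qquad 1_N\otimes\xi^\dagger\tag{3}$$
are $B$-linear. The same holds for $1_N\otimes\ell$, where $\ell$ is any $B$-linear functional. Decomposing $N$ into simple modules shows that $x\mapsto A(xK_\rho\xi)$ lies in $\mathcal S$ for all $\xi\in N^B$ and $A\in\operatorname{Hom}_B(N,V)$.

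Let $U$ act on $\operatorname{Hom}(N,N')=N^\vee\otimes N'$ by $u\cdot Z=u_{(2)}ZS^{-1}(u_{(1)})$. The $B$-fixed vectors are exactly the $B$-linear maps. Indeed, a $B$-linear $Z$ satisfies $b\cdot Z=Zb_{(2)}S^{-1}(b_{(1)})=\epsilon(b)Z$. A fixed $Z$ satisfies $bZ=(b_{(2)}\cdot Z)b_{(1)}=Zb$.

If $Z':N'\to N$ is $B$-linear, then the functional
$$Z\mapsto\operatorname{tr}_q(Z'Z)\tag{4}$$
is $B$-linear, because $S^{-1}(b_{(1)})K_{2\rho}b_{(2)}=\epsilon(b)K_{2\rho}$. In the same way, $\operatorname{tr}_q$ is $U$-linear.

Call $\lambda\in\Lambda^+$ *deep* if all $\langle\lambda,a_i^\vee\rangle$ are sufficiently large for the modules under discussion. Put $\xi_\lambda^-=\xi_{\lambda,w_0\lambda}$. Since $P_\lambda^-=1$,
$$\phi_A^+=Av_\lambda,\qquad \phi_A^-=A\xi_\lambda^-/\|\xi_\lambda^-\|^2.\tag{5}$$

**Lemma 1.**

(a) *For $U$-modules $N,N'$, the dimension of $\operatorname{Hom}_B(N,N')$ has its classical value.*

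(b) *The maps $A\mapsto\phi_A^\pm$ from $\operatorname{Hom}_B(L(\lambda),V)$ to $V^M$ are injective. They are bijective for deep $\lambda$.*

(c) *$P_\omega\mathcal S_\mu\subset\sum_{\nu\in\Omega(\omega)}\mathcal S_{\mu+\nu}$, where nondominant indices are omitted.*

*Proof.* (a) By (F2), this dimension counts the summands of $N^\vee\otimes N'$ with highest weight in $\Lambda^+$. The same holds classically.

(b) For every $j$, the algebra $B$ contains an element $F_jK_j+(\text{positive weight})$ and its adjoint $E_j+(\text{negative weight})$. Induction on weights gives $L(\lambda)=Bv_\lambda=B\xi_\lambda^-$. This proves injectivity. It also reduces surjectivity to the case where $V=N$ is a $U$-module.

In that case $\dim\operatorname{Hom}_B(L(\lambda),N)$ is the sum over $\nu\in\Lambda$ of the multiplicities of $L(\lambda^*+\nu)$ in $L(\lambda^*)\otimes N$. By the Parthasarathy–Ranga Rao–Varadarajan formula, this multiplicity is
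$$\dim\{v\in N_\nu:\ E_j^{\langle\lambda^*,\alpha_j^\vee\rangle+1}v=0\text{ for all }j\}.$$
For deep $\lambda$ the white conditions are vacuous. The black conditions say $E_jv=0$, and this forces $F_jv=0$ because $(\nu,\alpha_j)=0$. So the sum is $\dim N^M$.

(c) The product $P_\omega\phi_A$ is a multiple of $(A\otimes\xi_\omega^\dagger)\big(xK_\rho(\xi_\mu\otimes\xi_\omega)\big)$. It therefore lies in a sum of spaces $\mathcal S_{\mu+\nu}$ with $\nu\in\Lambda$ a weight of $L(\omega)$. Comparing exponents modulo $\mathbb ZR$, we need only the $\nu\in\omega+\mathbb ZR$. These weights form a $W$-stable set of elements $\le\omega$, so they lie in $\Omega(\omega)$. ∎

**Lemma 2.**

(a) *For $B$-linear $Z:N\to N'$ and $Z':N'\to N$, we have $\operatorname{tr}_q(Z'Z)=\operatorname{tr}_q(ZZ')$.*

(b) *Let $A:L(\lambda)\to V$ and $C:L(\mu)\to V$ be $B$-linear. Then $\langle\phi_A,\phi_C\rangle$ is $W$-invariant on $\mathbb T_c$, and $(\phi_A,\phi_C)=0$ if $\lambda\ne\mu$. If $\lambda=\mu$, then $(P_\lambda,P_\lambda)>0$ and*
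$$(\phi_A,\phi_C)=(P_\lambda,P_\lambda)\,\operatorname{tr}_q(C^\dagger A)/\|\xi_\lambda\|^2.\tag{6}$$

*Proof.* Pair the fixed vector $Z$ with the functional (4). The resulting function
$$F(x)=\operatorname{tr}(Z'\,xK_\rho\,Z\,x^{-1}K_\rho)$$
lies in $\mathcal S(\mathbb C)=\mathbb C[\Lambda]^W$. Here $x$ is extended to a character of the full weight lattice. The identity $F(q^{-\rho})=F(q^\rho)$ is (a).

For (b), take $Z=\xi_\lambda\xi_\mu^\dagger$ and $Z'=C^\dagger A$. On $\mathbb T_c$ we get $F=q^{(\rho,\lambda+\mu)}\langle\phi_A,\phi_C\rangle$. The number $h(F)$ is the value of (4) on the $U$-invariant component of $Z$. That component is zero if $\lambda\ne\mu$. Otherwise it is $(\operatorname{tr}_qZ/\operatorname{tr}_q1)\cdot1$, with a positive coefficient.

So $(\phi_A,\phi_C)$ is a positive constant times $\operatorname{tr}_q(C^\dagger A)$, and the constant is independent of $V$. Take $A=C=\xi_\lambda^\dagger$ and use (a) to get (6). ∎

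Lemma 2 gives the first two assertions of Theorem A(1).

Choose a basis of $\mathcal S_\lambda$ for a deep $\lambda$, and let $\Psi(x)$ be the matrix with these columns. By Lemma 1(b) it is square and its top coefficient is invertible, so $\det\Psi\ne0$. Put $G_w(x)=\Psi(wx)\Psi(x)^{-1}$.

On $\mathbb T_c$ the matrix $\Psi^\dagger\Psi$ is $W$-invariant, so $G_w$ is unitary there. For $\phi\in\mathcal S$ the vector $\Psi^\dagger\phi$ is also $W$-invariant, which gives $\phi(wx)=G_w(x)\phi(x)$. Uniqueness and the cocycle identity follow from $\det\Psi\ne0$. This proves Theorem A(1).

## 4. The braiding and the proof of Theorem A(2)

Let $\mathcal R=\sum r'\otimes r''$ be the universal R-matrix. Its Cartan part is $q^{-(\mathrm{wt},\mathrm{wt})}$. Each of its other terms strictly raises the weight in the first factor and lowers it in the second. The map $\check{\mathcal R}=\mathrm{flip}\circ\mathcal R$ is $U$-linear, and
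$$\mathcal R^*=\mathcal R_{21},\qquad \mathcal R^{-1}=(1\otimes S^{-1})\mathcal R$$
(see, for example, [DM]). For $\lambda,\mu\in\Lambda^+$ define
$$\kappa_{\lambda\mu}:L(\mu)\to L(\lambda),\qquad \kappa_{\lambda\mu}v=(1\otimes\xi_\mu^\dagger)\check{\mathcal R}(v\otimes\xi_\lambda)=\sum\langle r'v,\xi_\mu\rangle\,r''\xi_\lambda .$$
By (3) this map is $B$-linear. The stated properties of $\mathcal R$ give
$$\kappa_{\lambda\mu}^\dagger=\kappa_{\mu\lambda},\qquad \kappa_{\lambda\mu}v_\mu=K_{-\mu}\xi_\lambda .$$
Since $w_0y_\mu=q^{-\rho-\mu}$, every $B$-linear $A:L(\lambda)\to V$ satisfies
$$A\kappa_{\lambda\mu}v_\mu=q^{(\rho,\lambda)}\phi_A(w_0y_\mu).\tag{7}$$

The next lemma yields both the duality and the norm formula.

**Lemma 3.** *For $B$-linear $A:L(\lambda)\to V$ and $C:L(\mu)\to V$,*
$$\operatorname{tr}_q(\kappa_{\lambda\mu}C^\dagger A)=q^{(\rho,\lambda)}\|\xi_\mu\|^2\,\langle\phi_A(y_\mu),\phi_C^-\rangle.\tag{8}$$

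*Proof.* The map $Z=C^\dagger A$ is a $B$-fixed vector of $L(\lambda)^\vee\otimes L(\mu)$. Apply to it the $U$-linear map
$$\check{\mathcal R}^{-1}:\ f\otimes v\mapsto\sum r'v\otimes\big(f\circ S^{-2}(r'')\big).$$
Then apply to the second factor the functional $f\mapsto f(K_{2\rho}\xi_\lambda)$, which is $B$-linear by (4). The result is the $B$-fixed vector
$$\eta=\sum r'ZK_{2\rho}r''\xi_\lambda\in L(\mu).$$
By (F2), $\eta=c\,\xi_\mu$ for a scalar $c$. We compute $c$ in two ways.

First, by the definition of $\kappa_{\lambda\mu}$,
$$c\|\xi_\mu\|^2=\langle\eta,\xi_\mu\rangle=\operatorname{tr}_q(\kappa_{\lambda\mu}Z).$$
Second, only the Cartan part of $\mathcal R$ contributes to the lowest weight component of $\eta$. Hence
$$c\|\xi_\mu^-\|^2=\langle\eta,\xi_\mu^-\rangle=\langle AK_{2\rho+\mu^*}\xi_\lambda,\ C\xi_\mu^-\rangle .$$
By (5), this gives $c=q^{(\rho,\lambda)}\langle\phi_A(y_\mu),\phi_C^-\rangle$. ∎

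By Lemma 2(a), the complex conjugate of the left side of (8) is
$$\operatorname{tr}_q(A^\dagger C\kappa_{\mu\lambda})=\operatorname{tr}_q(\kappa_{\mu\lambda}A^\dagger C).$$
Apply (8) to this trace too, and use $\|\xi_\mu\|^2=q^{(\rho,\mu)}p_\mu$. This proves Theorem A(2).

## 5. Proof of Theorem A(3)

We first prove an interpolation statement.

**(I)** *For a finite set $\Omega\subset\Lambda$ and generic $x$, the map $\mathcal S\to(V^M)^\Omega$, $\phi\mapsto(\phi(xq^\nu))_\nu$, is onto.*

For generic $x$ the points $xq^\nu$ lie in distinct $W$-orbits, and $\Psi$ is invertible at each of them. By Lemma 1(c), $\mathcal S$ is a module over $\mathbb C[\Lambda]^W$, and this ring separates orbits. This proves (I). In particular, a difference operator that kills $\mathcal S$ is zero. Uniqueness and commutativity will follow from this.

Define $D$ on $\mathcal S$ by letting it act on $\mathcal S_\lambda$ by the real number $m_{\omega^*}(y_\lambda)=m_\omega(q^{\lambda+\rho})$. Put $\Omega=\Omega(\omega)$. For deep $\mu$ and $\psi\in\mathcal S_\mu$, Lemma 1 gives
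$$m_{\omega^*}\psi=\sum_{\nu\in\Omega}\psi_\nu,\qquad \psi_\nu\in\mathcal S_{\mu+\nu^*},\qquad \psi_\nu^-=Z_\nu(\mu)\psi^-,$$
for certain $Z_\nu(\mu)\in\operatorname{End}V^M$. The coefficient of $e^{w_0(\mu+\omega^*)}$ shows that $Z_\omega(\mu)=1$.

For $\phi\in\mathcal S_\lambda$, two applications of duality give
$$p_\mu\langle(D\phi)(y_\mu),\psi^-\rangle=p_\lambda\langle\phi^-,(m_{\omega^*}\psi)(y_\lambda)\rangle=\sum_\nu p_{\mu+\nu^*}\langle\phi(y_\mu q^\nu),Z_\nu(\mu)\psi^-\rangle .$$
Since $\psi^-$ is arbitrary, every $\phi\in\mathcal S$ satisfies
$$(D\phi)(y_\mu)=\sum_{\nu\in\Omega}\frac{p_{\mu+\nu^*}}{p_\mu}\,Z_\nu(\mu)^\dagger\,\phi(y_\mu q^\nu).\tag{9}$$

By (I), we can choose elements of $\mathcal S$ whose images form a basis of $(V^M)^\Omega$ for generic $x$. Define rational matrices $C_\nu$ by requiring $D\phi=\sum C_\nu\Gamma_\nu\phi$ for these elements. At every $y_\mu$ with $\mu$ deep, outside a hypersurface, the $C_\nu$ equal the coefficients in (9). These points are Zariski dense, so $D=\sum C_\nu\Gamma_\nu$ on all of $\mathcal S$. Moreover $C_\omega$ is the scalar function $c_\omega$ determined by
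$$c_\omega(y_\mu)=p_{\mu+\omega^*}/p_\mu,\tag{10}$$
which does not involve $V$.

Finally, write out $(D\phi)(x)=G_w(x)^{-1}(D\phi)(wx)$ and compare coefficients using (I). This gives
$$C_{w^{-1}\nu}(x)=G_w(x)^{-1}C_\nu(wx)\,G_w(xq^{w^{-1}\nu}).$$
Taking $\nu=\omega$ completes the proof. ∎

## 6. Rank one

From now on $R$ is reduced. In this section $R=\{\pm a\}$. Write $z=e^a$, $t=t_a$, $k=k_a$ and $X_n=L(na/2)$, with highest weight vector $v_n$.

**Lemma 4.**

(a) *There are multiplicity-free $B$-modules $H_d$, no two sharing a constituent, such that $X_n\cong\bigoplus_{d\le n}H_d$.*

(b) *We have $V^M=\bigoplus_d\pi_dV^M$. The map $A\mapsto Av_n$ is a bijection from $\operatorname{Hom}_B(X_n,V)$ onto $\bigoplus_{d\le n}\pi_dV^M$.*

(c) *For $\phi\in\mathcal S$, the function $\pi_d\phi$ is $\delta_d=z^{-d/2}(tz;q_a)_d$ times a $W$-invariant vector-valued polynomial.*

*Proof.* (a) Classically, $X_n$ is the space of harmonic polynomials of degree $n$ in $2k+2$ variables. It restricts to the sum of the harmonics of degrees $0,\dots,n$ in $2k+1$ variables. By Lemma 1(a),
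$$\dim\operatorname{Hom}_B(X_n,X_{n'})=1+\varepsilon\min(n,n'),$$
where $\varepsilon=2$ if $2k=1$ and $\varepsilon=1$ otherwise.

All $B$-types are semisimple. In their Grothendieck group, the classes $H_0=[X_0]$ and $H_d=[X_d]-[X_{d-1}]$ are therefore orthogonal, and $H_d$ has squared norm $\varepsilon$ for $d>0$. If $\varepsilon=1$, then $H_d$ is a simple module, because its dimension is positive. If $\varepsilon=2$, then $B$ is commutative and $\dim H_d=2$, so $H_d$ is a sum of two distinct characters.

(b) For large $n$, the map $A\mapsto Av_n$ is a bijection onto $V^M$ by Lemma 1(b). Split $A$ according to (a). This gives the decomposition of $V^M$ and shows that $\dim\pi_dV^M=\dim\operatorname{Hom}_B(H_d,V)$. For arbitrary $n$, the map is then an injection between spaces of equal dimension.

(c) We may assume that $V$ is a simple constituent of $H_d$. Then $\dim\operatorname{Hom}_B(X_n,V)$ is $1$ for $n\ge d$ and $0$ for $n<d$. Choose a nonzero $A:X_d\to V$.

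For $l<d$, the composite of $A$ with $\kappa:X_l\to X_d$ must vanish. By (7), $\phi_A$ vanishes at $q^{-\rho-la/2}$, where $z=t^{-1}q_a^{-l}$. Now $z^{d/2}\phi_A$ is a polynomial in $z$ of degree at most $d$, and we have found $d$ zeros. Hence $\phi_A$ is $\delta_d$ times a constant vector.

The functions $(z^{1/2}+z^{-1/2})^l\phi_A$, for $0\le l\le n-d$, are linearly independent. They lie in $\sum_{n'\le n}\mathcal S_{n'a/2}$ by Lemma 1(c), and they span it by dimension. ∎

The factor that appears in $G_i$ is the ratio
$$\frac{\delta_d(z^{-1})}{\delta_d(z)}=\prod_{l=0}^{d-1}\frac{z-tq_a^l}{1-tq_a^lz}.\tag{11}$$

## 7. Proof of Theorem B

**Step 1: the $\pi_{i,d}$ decompose $V^M$.** A weight $\nu\in\Lambda$ restricts on the $i$-th subdiagram to $\langle\nu,a_i^\vee\rangle a_i/2$. So $V^M$ is contained in the analogous space for $B_{(i)}$. By Lemma 4(b), each $u\in V^M$ equals $\sum_d\pi_{i,d}u$, and each term is killed by the black $E_j,F_j$ of $U_{(i)}$. The remaining black generators commute with $U_{(i)}$, and hence with $\pi_{i,d}$.

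It remains to check the weights. Let $g$ be a character of the weight lattice with $g(a_i)=1$, acting on $U$-modules. Conjugation by $g$ rescales the generators of $B_{(i)}$. It preserves the isomorphism class of every $X_n$, and so of every $H_d$. Hence $g$ commutes with $\pi_{i,d}$ on the ambient $U$-module. Thus $\pi_{i,d}$ changes weights only by elements of $\mathbb Za_i$, and $\pi_{i,d}u\in V^M$.

**Step 2: $\mathcal S\subset\mathcal Q$.** Decompose $L(\lambda)$ into simple $U_{(i)}$-modules spanned by weight vectors. Each nonzero component of $\xi_\lambda$ is $B_{(i)}$-fixed, so it is a spherical vector in a copy of some $X_n$. Let $\nu$ be the highest weight of that copy.

Its contribution to $\phi_A$ is $e^{\nu-na_i/2}$ times a rank-one spherical function. The first factor is $s_i$-invariant. Lemma 4(c) and (11) now give $\phi_A\in\mathcal Q$. In particular $G_{s_i}(x)=G_i(x^{a_i})$, and the cocycle identity gives (1).

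**Step 3: the top coefficients fill $V^M[\lambda]$.** Put $n_i=\langle\lambda,a_i^\vee\rangle$. Since $U_{(i)}v_\lambda\cong X_{n_i}$, every $Av_\lambda$ lies in $V^M[\lambda]$.

Conversely, let $u\in V^M[\lambda]$. Let $\tilde L=U\otimes_{U_{\mathfrak p}}\mathbb C_\lambda$ be the parabolic Verma module, with generator $\tilde v$. By (F1), $\tilde L\cong B\otimes_{\mathcal M}\mathbb C$. So there is a $B$-linear map $\tilde A:\tilde L\to V$ with $\tilde A\tilde v=u$.

The kernel of $\tilde L\to L(\lambda)$ is generated by the singular vectors $f_j=F_j^{\langle\lambda,\alpha_j^\vee\rangle+1}\tilde v$ for white $j$. By (F1), $Uf_j=Bf_j$. It therefore suffices to show that $\tilde Af_j=0$.

Let $j$ belong to the $i$-th subdiagram. By (F1) for that subdiagram, $f_j=b\tilde v$ for some $b\in B_{(i)}$. Then $bv_\lambda=0$. By Lemma 4(b), some $B_{(i)}$-linear map $U_{(i)}v_\lambda\to V$ sends $v_\lambda$ to $u$. Hence $\tilde Af_j=bu=0$. With Lemma 1(b), this gives the bijection in part 2.

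**Step 4: $\mathcal Q\subset\mathcal S$.** Let $0\ne\phi\in\mathcal Q$. Let $\lambda$ be a maximal exponent of $\phi$, with coefficient $u$. Suppose $\pi_{i,d}u\ne0$, and put $z=e^{a_i}$ and $n=\langle\lambda,a_i^\vee\rangle$.

The part of $\pi_{i,d}\phi$ with exponents in $\lambda+\mathbb Za_i$ is $e^\lambda g(z)$, where $g$ has highest power $z^0$ and some lowest power $z^{-r}$. The equation defining $\mathcal Q$ reads
$$(t_iz;q_i)_d\;z^{-n}g(z^{-1})=\prod_{l<d}(z-t_iq_i^l)\;g(z).$$
The lowest powers give $n=r$. Since $0<t_i,q_i<1$, the function $g$ vanishes at the $d$ points $z=t_i^{-1}q_i^{-l}$, $0\le l<d$. So $n\ge d$. Thus $\lambda$ is dominant and $u\in V^M[\lambda]$.

Subtract $\phi_{\lambda,u}$, which exists by Step 3. The finite set of dominant weights that are $\le$ some exponent of $\phi$ becomes strictly smaller. By induction, $\phi\in\mathcal S$. The same argument shows
$$\mathcal Q_{\le\lambda}=\bigoplus_{\mu\le\lambda}\mathcal S_\mu,\qquad \mathcal Q_{<\lambda}=\bigoplus_{\mu<\lambda}\mathcal S_\mu .$$
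By Theorem A(1),
$$\mathcal S_\lambda=\mathcal Q_{\le\lambda}\cap\mathcal Q_{<\lambda}^\perp.\tag{12}$$
Letzter's theorem identifies the inner product with the integral against $\nabla$. This proves parts 1 and 2.

**Step 5: symmetrization.** For a rational function $g:\mathbb T\to V^M$, put
$$(\operatorname{Sym}g)(x)=\sum_{w\in W}G_w(x)^{-1}g(wx)=\sum_{w\in W}(G_{w^{-1}}g)(wx).\tag{13}$$
By the cocycle identity, $\operatorname{Sym}g$ satisfies the equations defining $\mathcal Q$.

Choose $d_0$ with $\pi_{i,d}V^M=0$ for all $i$ and all $d>d_0$. Put $\Pi=\prod_{a>0}(t_ae^a;q_a)_{d_0}$. The roots $b_l$ in (1) are distinct and positive, so every $\Pi G_w$ is a polynomial. Hence $\operatorname{Sym}(\Pi g)\in\mathcal Q$ for every polynomial $g$.

For $\mu\in\Lambda^+$ and $a>0$ we have $0<y_\mu^a<1$. So $\Pi(y_\mu)\ne0$, every $G_w$ is regular at $y_\mu$, and $y_\mu$ has trivial stabilizer. Choose $g$ with a prescribed value at $y_\mu$ and vanishing on the rest of its orbit. This shows that evaluation at $y_\mu$ maps $\mathcal S$ onto $V^M$.

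**Step 6: norms.** For $B$-linear $A:L(\lambda)\to V$, put $\chi=q^{-(\rho,\lambda)}\phi_{A\kappa_{\lambda\mu}}\in\mathcal S_\mu$. By (7),
$$\chi^+=\phi_A(w_0y_\mu)=G_{w_0}(y_\mu)\phi_A(y_\mu).$$
By (6), Lemma 2(a) and (8),
$$(\chi,\psi)=(P_\mu,P_\mu)\,\langle\phi_A(y_\mu),\psi^-\rangle\qquad(\psi\in\mathcal S_\mu).$$
By linearity and Step 5, we may replace $\phi_A(y_\mu)$ by any $v\in V^M$. Thus $u=G_{w_0}(y_\mu)v$ lies in $V^M[\mu]$, and
$$(\phi_{\mu,u},\psi)=(P_\mu,P_\mu)\,\langle v,\psi^-\rangle .$$
If $\psi\in\mathcal S_\mu$ is orthogonal to all these $\phi_{\mu,u}$, then $\psi^-=0$ and so $\psi=0$. Hence $G_{w_0}(y_\mu)$ maps onto $V^M[\mu]$.

Finally, divide $\psi(w_0x)=G_{w_0}(x)\psi(x)$ by $x^{w_0\mu}$ and let all $x^{a_i}\to0$. This gives $\psi^+=\sigma\psi^-$. Each $G_i(0)$ is invertible, so part 3 follows.

**Step 7: the function $c_\omega$.** The Macdonald–Cherednik evaluation formula [M, §5.3] states that
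$$p_\mu=q^{-(\rho,\mu)}\prod_{a>0}\frac{(t_aq^{(\rho,a)};q_a)_{\langle\mu,a^\vee\rangle}}{(q^{(\rho,a)};q_a)_{\langle\mu,a^\vee\rangle}} .$$
In particular $p_\mu=p_{\mu^*}$. So (10) becomes $c_\omega(q^{\rho+\mu^*})=p_{\mu^*+\omega}/p_{\mu^*}$, which gives part 4. ∎

## 8. Proof of Theorem C

Put $z=e^{a_i}$. From the definition of $T_i$,
$$T_if=t_if\iff s_if=f,\qquad T_if=-f\iff s_if=\frac{z-t_i}{1-t_iz}f .$$
These are the equations of $\mathcal Q$ for $d=0$ and $d=1$. So the space $\mathcal Q_Y$ of $Y$-valued elements of $\mathcal Q$ is
$$\mathcal Q_Y=\{\phi\in Y\otimes\mathbb C[\Lambda]:\tau_i\phi=T_i\phi\text{ for all }i\}.$$

The projection $\operatorname{pr}_Y$ is self-adjoint and commutes with every $\pi_{i,d}$. By (12) it preserves each $\mathcal S_\lambda$, so $\mathcal Q_Y=\bigoplus_\lambda\operatorname{pr}_Y\mathcal S_\lambda$. By Lemma 1(b), the coefficients of the elements of $\mathcal Q_Y$ span $Y$. The $\tau_i$ therefore inherit the braid relations from the $T_i$. They satisfy $(\tau_i-t_i)(\tau_i+1)=0$ by definition.

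Since $\mathbb C[\Lambda]=\bigoplus\mathcal E_\lambda$, the main assertion follows once we show $\operatorname{pr}_Y\mathcal S_\lambda\subset Y\otimes\mathcal E_\lambda$. Fix $v\in Y$ and $\nu\in\Omega(\lambda)\setminus W\lambda$, and put $\psi=\operatorname{Sym}(e^\nu\gamma v)$. We claim that $\psi\in\mathcal Q_{<\lambda}$.

*The function $\psi$ is a polynomial.* On $Y$, the numerator of $\gamma$ clears the denominators of every $G_w$. By (13), $\psi$ has at most simple poles along the hypersurfaces $x^a=1$, and no others.

The function $\chi=(1-e^{a_i})\psi$ satisfies $\chi(s_ix)=-x^{-a_i}G_i(x^{a_i})\chi(x)$. The reflection $s_i$ fixes the hypersurface $x^{a_i}=1$ pointwise, and $G_i(1)=1$. So $\chi$ vanishes there, and $\psi$ has no pole there. The identity $\psi(x)=G_w(x)^{-1}\psi(wx)$ handles the other roots, because $G_w^{-1}$ has no pole along any component of $x^a=1$.

*Its exponents are $<\lambda$.* Both $G_w(x)^{-1}$ and $\gamma(wx)$ expand as power series in the $x^{-a_i}$. So every exponent of $\psi$ is $\le w\nu$ for some $w$, and $w\nu<\lambda$. This proves the claim.

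Now let $\phi\in\mathcal S_\lambda$. By (12) and the unitarity of $G_w$,
$$0=\int_{\mathbb T_c}\langle\phi,\psi\rangle\nabla=|W|\int_{\mathbb T_c}\langle\phi,v\rangle\,\overline{e^\nu\gamma}\;\nabla .$$
Each term is integrable because $\bar\gamma\nabla$ is continuous. By (2), $\langle\phi,v\rangle\in\mathcal E_\lambda$. This proves the main assertion.

For cases 1 and 2 we use the following observation. Suppose $v$ generates $Y$ under the $\tau_i$, that $\tau_iv=t_iv$ for $i\in J$, and that $\dim Y=|W/W_J|$. Then $Y$ is induced from this character of the parabolic Hecke subalgebra. The $\tau_i$ are self-adjoint, so $\phi\mapsto\langle\phi,\cdot\,\rangle$ identifies $\operatorname{pr}_Y\mathcal S_\lambda$ with the conjugate-linear intertwiners $Y\to\mathcal E_\lambda$. By Frobenius reciprocity, $\phi\mapsto\langle\phi,v\rangle$ is a bijection from $\operatorname{pr}_Y\mathcal S_\lambda$ onto $\mathcal E_\lambda^{W_J}$.

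**Case 1.** Let $Y$ be spanned by the extremal vectors $v_\nu\in L(\omega)$, $\nu\in W\omega$. They lie in $L(\omega)^M$. If $\langle\nu,a_i^\vee\rangle=0$, then $v_\nu$ is $U_{(i)}$-fixed. If $\langle\nu,a_i^\vee\rangle=1$, then $v_\nu$ and $v_{s_i\nu}$ are the highest and lowest vectors of a copy of $X_1$. On that copy, $\pi_{i,0}$ projects onto the spherical vector, which is a combination of these two vectors with both coefficients nonzero. So $Y$ is single-petaled and generated by $v_\omega$, and the observation applies with $W_J=W_\omega$.

**Case 2.** Let $Y$ be spanned by the $n!$ tensors $e_{w(1)}\otimes\dots\otimes e_{w(n)}$. Two tensors that differ by exchanging the letters $i$ and $i+1$ span the zero weight space of a copy of $\mathbb C^2\otimes\mathbb C^2=X_0\oplus X_1$. The generator of $X_0$ involves both tensors. The zero weight vector of $X_1$ is orthogonal to the spherical vector, so it lies in $H_1$. Hence $Y$ is single-petaled and generated by $e_1\otimes\dots\otimes e_n$. The observation applies with $J=\emptyset$.

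**Case 3.** By Lemma 1(a), $\dim\operatorname{Hom}_{B_{(i)}}(H_d,N)$ has its classical value. By the branching rule for $\mathfrak{so}_{2k+2}\supset\mathfrak{so}_{2k+1}$, harmonics of degree $d$ occur in the simple module of highest weight $\nu$ only if $d\le\nu_1=\langle\nu,a_i^\vee\rangle$. This gives the criterion. For a root $\beta$ of $\mathfrak g$, the number $\langle\beta,a_i^\vee\rangle$ is zero or half a Cartan integer of the restricted root system. It is therefore at most $3/2$. ∎

## 9. K-types on both sides

Let $V$ and $V'$ be $B$-types, with $V'$ contained in a $U$-module $N$. The matrix spherical functions of type $(V,V')$ are the maps $\Phi(u)=A\,u\,C$, where $N'$ is a $U$-module and $C:V'\to N'$ and $A:N'\to V$ are $B$-linear.

**Proposition 5.** *Their restrictions to the torus are exactly the functions*
$$\Phi(K_{\beta+\rho})=\phi(q^\beta)\circ K_{\beta+\rho}|_{V'},\qquad \phi\in\mathcal S(\operatorname{Hom}(N,V)).$$

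*Proof.* Extend $C$ by zero on the orthogonal complement of $V'$. Then $C$ is a $B$-fixed vector of $\operatorname{Hom}(N,N')$. Composition with $A$ is a $B$-linear map from this module to the $B$-type $\operatorname{Hom}(N,V)$. So $\phi(q^\beta)=AK_{\beta+\rho}CK_{-\beta-\rho}$ lies in $\mathcal S(\operatorname{Hom}(N,V))$.

Conversely, let $A':L(\lambda)\to\operatorname{Hom}(N,V)$ be $B$-linear. Take $N'=N\otimes L(\lambda)$, $Cn=n\otimes\xi_\lambda$ and $A(n\otimes v)=A'(v)n$. The map $A$ is $B$-linear, because
$$A(b_{(1)}n\otimes b_{(2)}v)=b_{(3)}A'(v)S^{-1}(b_{(2)})b_{(1)}n=b\,A'(v)n .$$
Finally, $AK_{\beta+\rho}C=A'(K_{\beta+\rho}\xi_\lambda)\circ K_{\beta+\rho}$. ∎

So for reduced $R$, Theorem B describes the space of matrix spherical functions for every pair of $B$-types. The three rank-two examples of [MS] take $V=V'=N$ to be the vector representation in type AI, type AII or group type A. There $\operatorname{End}N$ has only roots and $0$ as weights, so Theorem C applies to these families in every rank.
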